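\documentclass[prd,aps,amssymb,amsmath]{revtex4}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\ee}{\mathbf{e}}

\begin{document}
\title{The Coulomb phase of the compact abelian Higgs model\\ extends to the scalar critical point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The four dimensional compact abelian Higgs model is studied with the Wilson action and an unconstrained radial mode. We prove that at weak gauge coupling it has a Coulomb phase wherever the ungauged scalar field is massive. The photon propagator lies between two multiples of $1/p^2$, and a local gauge invariant correlation decays no faster than $|x|^{-4}$ along a lattice diagonal. The threshold for the gauge coupling is an absolute constant. It does not depend on the Higgs charge, the quartic coupling or the distance to the scalar critical point.
\end{abstract}
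\maketitle

\section{Introduction}

The compact $U(1)$ Higgs model in four dimensions is expected to have Higgs, confinement and Coulomb regimes, of which only the last contains a massless photon \cite{Fradkin}. Jora \cite{Jora} proposed to tell them apart by the two point function of the gauge field, without freezing the length of the scalar. In that work the Coulomb propagator $1/p^2$ comes from an approximate Lagrangian in which the scalar has decoupled. Here we establish this behavior in the interacting lattice theory.

Let $\beta=1/e^2$ and let $\kappa$ be the hopping parameter. Exponential clustering has been proved in parts of the Higgs and confinement regimes \cite{OS,BBIJ,CY}. The weak coupling phase of the pure gauge theory was established in \cite{Guth,FS,King}, and \cite{FS} also treats $\mathbb Z_N$ theories with large $N$. For noncompact gauge fields, which have no monopoles, massless regions with charged matter are known \cite{BFS,BS,BN}. For the compact model with matter, the closest results concern Wilson loops and the Fredenhagen--Marcu ratio at small $\kappa$ \cite{Kondo,Barata}. The latest is due to Forsstr\"om \cite{Forsstrom}: for a scalar of fixed length and any charge, the ratio vanishes if the pure gauge theory is deconfined and $\kappa$ is small enough. These statements do not concern the photon propagator. We know of no earlier proof of a massless photon in the compact model with a dynamical scalar of unit charge.

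We give such a proof for every charge, every quartic coupling and every $\kappa$ below the critical value $\kappa_c$ of the ungauged model, with a single threshold for $\beta$. The scalar correlation length is thus unrestricted at fixed gauge coupling, and we do not expand in $\kappa$. Two inequalities are used instead. The first bounds the vacuum polarization in an arbitrary background by its value at zero field. The second controls the monopoles through reflection positivity, without any information about the decay of correlations.

\section{The set-up}

\subsection{The model}

Each link of $\mathbb Z^4$ carries an angle $A_{xy}=-A_{yx}$ and each site a complex field $\Phi_x=\rho_xe^{i\psi_x}$. The plaquette angle $\theta_P$ is $(dA)_P$ reduced to $[-\pi,\pi]$. In a box $\Lambda$ with free boundary conditions the weight is
\begin{equation}
\exp\Big[\beta\sum_P\cos\theta_P+\kappa\sum_{\av{xy}}{\rm Re}\big(\bar\Phi_xe^{iqA_{xy}}\Phi_y\big)-\sum_x\big(|\Phi_x|^2+\lambda(|\Phi_x|^2-1)^2\big)\Big].
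\label{model}
\end{equation}
The charge $q\geq1$ is an integer and $0<\lambda\leq\infty$, where $\lambda=\infty$ means $|\Phi_x|=1$.

We use Ginibre's inequalities \cite{Ginibre} in the following form. The expectation of a monomial in the $\rho_x$ times the cosine of an integer combination of angles is nonnegative, and is nondecreasing in each plaquette coupling and each link coupling. Hence the law of $A$ converges as $\Lambda\uparrow\mathbb Z^4$ to a state $\av{\cdot}$ invariant under all lattice symmetries.

Setting $A=0$ gives the ungauged model $\av{\cdot}^0_\Lambda$. Its critical point is
\begin{equation}
\kappa_c(\lambda)=\sup\big\{\kappa:\ \sup\nolimits_\Lambda\av{\bar\Phi_x\Phi_y}^0_\Lambda\ \text{decays exponentially in }|x-y|\big\}.
\end{equation}
By monotonicity the decay holds for all $\kappa<\kappa_c$.

Lattice forms have the $\ell^2$ product $(\cdot,\cdot)$ and norm $\|\cdot\|$. The Laplacian $\Delta=dd^*+d^*d$ has symbol $|\hat p|^2$, where $\hat p_\mu=e^{ip_\mu}-1$. Test forms have finite support unless stated otherwise. For a random form $X$ we write $X(f)=(X,f)$, and $\|\cdot\|_2$ is the $L^2$ norm in the state $\av\cdot$. The letter $C$ denotes absolute constants.

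\subsection{The field strength and the result}

Because of monopoles \cite{DT}, $\theta$ does not obey the Bianchi identity and has no real vector potential. We correct it near clusters of large plaquettes.

Fix smooth $2\pi$ periodic functions $h$ and $u$. The function $h$ is odd, with $h(t)=t$ for $|t|\leq1$. The function $u$ is even and takes values in $[0,1]$, with $u=0$ for $|t|\leq\frac12$ and $u=1$ for $1\leq|t|\leq\pi$. Put $M=d\,h(\theta)$. If all six faces of a cube have $|\theta_P|\leq1$, then $M$ vanishes on it, being a multiple of $2\pi$ of modulus at most $6$.

Call two plaquettes adjacent if they lie in a common unit hypercube. For a finite connected set $K$ of plaquettes, let $\partial K$ be the set of plaquettes outside $K$ adjacent to it. Let $M_K$ be the restriction of $M$ to the cubes with a face in $K$. Let $Q_K$ be the smallest box containing $K$, enlarged by one on every side. Its sides are at most $|K|+2$.

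The forms supported on the cells of $Q_K$ that do not lie in its boundary are preserved by $d$. This complex is a tensor product of four one dimensional complexes, so its Laplacian $\Delta_K$ is a sum of four nonnegative operators. On each component of a 3-form, one of them is a Dirichlet Laplacian. Therefore $\Delta_K\geq4/(|K|+2)^2$ on 3-forms. Set $T_K=d^*\Delta_K^{-1}$, with the adjoint taken in this complex. Then
\begin{equation}
\|T_K\|\leq|K|+2,\qquad dT_K\omega=\omega\quad\text{if }d\omega=0.
\label{fill}
\end{equation}
Define
\begin{align}
&w_K=\prod_{P\in K}u(\theta_P)\prod_{P\in\partial K}\big(1-u(\theta_P)\big),\qquad Y^{(n)}=\sum_{|K|=n}w_K\,T_KM_K,\nonumber\\
&F^{(N)}=h(\theta)-\sum_{n=1}^NY^{(n)},\qquad F=\lim_{N\to\infty}F^{(N)}.
\label{defF}
\end{align}
Each $Y^{(n)}_P$ is a smooth function of the plaquette angles within distance $n+2$ of $P$. Thus $F^{(N)}$ is local, bounded and gauge invariant. It transforms as a 2-form under all lattice symmetries.

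In the theorem $\chi=\chi(\kappa,\lambda)$ is the polarizability of the ungauged model. It is defined in Lemma 2 and is finite for all $\kappa<\kappa_c$. We put
\begin{equation}
\eps=\exp(-\beta/40),\qquad e_-^2=\frac{(1-3\eps)^2}{\beta+q^2\chi},\qquad e_+^2=\frac1\beta\Big(1+\frac C\beta\Big).
\end{equation}

\medskip\noindent{\bf Theorem.} {\it There is an absolute constant $\beta_0$ such that the following holds for all $\beta\geq\beta_0$, $q\geq1$ and $0<\lambda\leq\infty$.

(a) For every $\kappa\geq0$ the limit $F$ exists in $L^2$ and $dF=0$.

(b) For every $\kappa<\kappa_c(\lambda)$ and every test 2-form $f$, with $j=d^*f$,
\begin{equation}
e_-^2\,(j,\Delta^{-1}j)\ \leq\ \av{F(f)^2}\ \leq\ e_+^2\,(j,\Delta^{-1}j).
\label{main}
\end{equation}
The upper bound holds for every $\kappa\geq0$.

(c) Let $\kappa<\kappa_c(\lambda)$, and let $N\geq0$ satisfy $1+q^2\chi\leq\exp[(N+1)\beta/25]$. Then
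\begin{equation}
\liminf_{m\to\infty}\ \Big(-m^4\big\langle F^{(N)}_{12}(0)\,F^{(N)}_{12}(m\ee_1-m\ee_2)\big\rangle\Big)>0.
\label{power}
\end{equation}
Since $\av{F^{(N)}}=0$, the state does not cluster exponentially.}

\medskip The proof occupies Sec.~III and rests on the next three lemmas.

\subsection{Large plaquettes}

\noindent{\bf Lemma 1.} {\it For all couplings and every finite set $K$ of plaquettes,
\begin{equation}
{\rm Prob}\big(|\theta_P|\geq\tfrac12\ \text{for all }P\in K\big)\leq\big(Ce^{-0.06\beta}\big)^{|K|},\qquad \av{\theta_P^6}\leq C\beta^{-3}.
\end{equation}}

\noindent{\it Proof.} Work in a finite box and let $H=\sum_{P\in K}(1-\cos\theta_P)$. For $0\leq s\leq\beta/2$, the derivative of $\log\av{e^{sH}}$ is the mean of $H$ in the model with coupling $\beta-s$ on $K$. By Ginibre's inequality the mean of each term can only increase when all other couplings are set to zero. It is therefore at most $C/(\beta-s)$. Integration gives $\av{e^{\beta H/2}}\leq C^{|K|}$, and this passes to infinite volume. Both claims follow, because $\frac12(1-\cos\frac12)>0.06$ and $1-\cos t\geq2t^2/\pi^2$ on $[-\pi,\pi]$. $\square$

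\subsection{Vacuum polarization in an arbitrary background}

Let $Z_\Lambda(a)=e^{-W_\Lambda(a)}$ be the partition function of the scalar field when $qA$ is replaced by a fixed real 1-form $a$. Write $\partial_b$ for the derivative in the direction of a test 1-form $b$, and put $\Pi_\Lambda(b)=\partial_b^2W_\Lambda(0)$.

\medskip\noindent{\bf Lemma 2.} {\it (i) For all $a$ and $b$ we have $\partial_b^2W_\Lambda(a)\leq\Pi_\Lambda(b)$.

(ii) If $\kappa<\kappa_c(\lambda)$, then $\Pi(b)=\lim_\Lambda\Pi_\Lambda(b)$ exists, and there is a least finite $\chi\geq0$ such that $\Pi(b)\leq\chi\|db\|^2$ for all $b$.}

\medskip Part (i) is the analogue of an inequality of Regev and Stephens-Davidowitz for Gaussian sums over lattices \cite{RSD}. We prove it by the duplication of variables of \cite{Ginibre,MMP}.

\medskip\noindent{\it Proof.} (i) Write $Z_\Lambda(v+v')Z_\Lambda(v-v')$ as an integral over two copies $(\rho,\psi)$ and $(\rho',\psi')$. Substitute $\psi=\xi+\xi'$ and $\psi'=\xi-\xi'$, which preserves normalized Haar measure. On a link $xy$ put $R=\rho_x\rho_y$, $R'=\rho'_x\rho'_y$, $U=(d\xi+v)_{xy}$ and $U'=(d\xi'+v')_{xy}$. The exponent on this link is $\kappa$ times
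\begin{equation}
R\cos(U+U')+R'\cos(U-U')=(R'+R)\cos U\cos U'+(R'-R)\sin U\sin U'.
\end{equation}
Expand the exponentials. In each term the angular integrals give $g(v)g(v')$ for a real function $g$. The radial integral is nonnegative, because
\begin{equation}
2(R'\pm R)=(\rho'_x+\rho_x)(\rho'_y\pm\rho_y)+(\rho'_x-\rho_x)(\rho'_y\mp\rho_y)
\end{equation}
and terms with an odd power of some $\rho'_x-\rho_x$ integrate to zero. Hence $Z_\Lambda(v+v')Z_\Lambda(v-v')$ is a positive semidefinite kernel in $(v,v')$. The Schwarz inequality at $v=(a+tb)/2$, $v'=(a-tb)/2$ gives
\begin{equation}
Z_\Lambda(a)^2Z_\Lambda(tb)^2\leq Z_\Lambda(a+tb)Z_\Lambda(a-tb)Z_\Lambda(0)^2.
\end{equation}
Take logarithms and compare the terms of order $t^2$, using that $Z_\Lambda$ is even.

(ii) First, $\mu=\max_x\av{|\Phi_x|^6}^0_\Lambda$ is bounded uniformly in $\Lambda$. For $\lambda<\infty$, integrate by parts with the vector field $|\Phi_x|^2\Phi_x$ at the maximizing site. H\"older's inequality then gives $4\lambda\mu\leq4\mu^{1/3}+(4\lambda+8\kappa)\mu^{2/3}$.

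Differentiation gives
\begin{equation}
\Pi_\Lambda(b)=\kappa\sum_{\av{xy}}b_{xy}^2\av{{\rm Re}\,\bar\Phi_x\Phi_y}^0_\Lambda-\kappa^2\Big\langle\Big(\sum_{\av{xy}}b_{xy}\,{\rm Im}\,\bar\Phi_x\Phi_y\Big)^2\Big\rangle^0_\Lambda .
\end{equation}
Each matrix element is a finite combination of bounded expectations that are monotone in $\Lambda$. So the limit exists and is translation invariant.

Write $\Phi=\Phi^1+i\Phi^2$. An off-diagonal matrix element is a sum of four terms $\pm\kappa^2\av{\Phi^1_x\Phi^1_{x'}\Phi^2_y\Phi^2_{y'}}^0_\Lambda$, where $x,y$ are the ends of one link and $x',y'$ those of the other. Given all $|\Phi^1|$ and $|\Phi^2|$, the signs of the two components are independent Ising ferromagnets. Let $g\in[0,1]$ be the conditional correlation of the signs of $\Phi^1_x$ and $\Phi^1_{x'}$. By the Schwarz and H\"older inequalities,
\begin{equation}
\big|\av{\Phi^1_x\Phi^1_{x'}\Phi^2_y\Phi^2_{y'}}^0_\Lambda\big|\leq\av{g\,|\Phi^1_x\Phi^1_{x'}|\,\rho_y\rho_{y'}}^0_\Lambda\leq\big(\mu\,\av{\Phi^1_x\Phi^1_{x'}}^0_\Lambda\big)^{1/2}.
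\end{equation}
The kernel of $\Pi$ therefore decays exponentially, and its symbol $\hat\Pi(p)$ is a smooth $4\times4$ matrix.

The Fourier coefficients of $Z_\Lambda(a)$ are nonnegative, so $a=0$ is a maximum and $\hat\Pi\geq0$. Gauge invariance gives $\hat\Pi(p)\hat p=0$. Letting $p\to0$ along each axis we get $\hat\Pi(0)=0$. The trace of $\hat\Pi$ is smooth, nonnegative and zero at the origin, so it is at most a multiple of $|\hat p|^2$. Hence $\hat\Pi(p)$ is at most a multiple of $|\hat p|^2-\hat p\hat p^\dagger$, which is the symbol of $d^*d$. $\square$

\subsection{A bound on structure factors}

Let $\tau_x$ denote translation. For a real continuous observable $O$ that depends on the links in $[-\ell,\ell]^4$, with integer $\ell\geq1$, write
\begin{equation}
G(x)=\av{O\,\tau_xO}=\int e^{ip\cdot x}\sigma(dp).
\end{equation}
Here $\sigma$ is a positive measure on the Brillouin zone. In this subsection $dp$ is normalized Lebesgue measure.

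\medskip\noindent{\bf Lemma 3.} {\it For all couplings, if $O$ is odd under the reflection $x_1\leftrightarrow x_2$, then $\sigma\leq C\ell^9\av{O^2}\,dp$.}

\medskip Reflection positivity in diagonal planes is well known \cite{FILS,KZ}. Spectral representations have been used to constrain two point functions of spin systems in \cite{Sokal,ADC,Qiu,frustrated}. We combine five diagonal reflections.

\medskip\noindent{\it Proof. Step 1: spectral representation.} For now $O$ need not be odd. Let $\alpha=\ee_\mu\pm\ee_\nu$ with $\mu\neq\nu$, and let $\Theta$ be the action on observables of $x\mapsto x-(\alpha\cdot x)\alpha$. No link crosses the plane $\alpha\cdot x=0$. A plaquette that crosses it has weight $\exp[\beta\cos(\vartheta-\Theta\vartheta)]$, where $\vartheta$ is the sum of $A$ along its two links on the positive side. This weight has positive Fourier coefficients. Conditioning on the variables in the plane, in a centered cube $\Lambda$, shows that $[X,X']=\av{\overline{\Theta X}X'}$ is positive semidefinite on local observables in the half space $\alpha\cdot x\geq0$.

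On the resulting Hilbert space, translations within the plane are unitary. If $\alpha\cdot v=1$, then $\tau_v$ is a contraction, by the usual iterated Schwarz inequality. Its adjoint is $\tau_{\alpha-v}=\tau_v\tau_{\alpha-2v}$, and $\alpha-2v$ lies in the plane. These operators thus form a commuting normal family, and the spectral theorem gives
\begin{equation}
[X,\tau_xX']=\int t^{\alpha\cdot x}e^{ik\cdot x}\,\nu_{XX'}(dt,dk)\qquad(\alpha\cdot x\geq0).
\end{equation}
Here $0\leq t\leq1$, and the formula for the adjoint gives $e^{ik\cdot\alpha}=1$. At $t=0$ we choose $k$ with this property. Also $|\nu_{XX'}|\leq\frac12(\nu_{XX}+\nu_{X'X'})$.

Take $X=\tau_{\ell\alpha}\Theta O$, $X'=\tau_{\ell\alpha}O$, $\nu=\nu_{XX'}$ and $L=4\ell$. Then
\begin{equation}
G(y)=\int t^{\alpha\cdot y-L}e^{ik\cdot y}\,\nu(dt,dk)\qquad(\alpha\cdot y\geq L).
\label{spectral}
\end{equation}
If $\Theta O=-O$, then $\nu=-\nu_{X'X'}$ is a negative measure.

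{\it Step 2: one reflection.} Let $E_\alpha$ denote the average over the shifts $p\mapsto p+s\alpha$, $0\leq s<2\pi$. Let $\sigma_n$ be the measure with Fourier coefficients $G(y)1_{\alpha\cdot y=n}$. It is the average of the shifts of $\sigma$ with weight $e^{-ins}$, so $|\sigma_n|\leq E_\alpha\sigma$.

Let $J$ denote the image of a measure under $(t,k,s)\mapsto p=k+s\alpha$. We claim that
\begin{equation}
J\big(|\nu|\,ds/2\pi\big)\leq E_\alpha\sigma.
\label{marginal}
\end{equation}
It suffices to prove this with $\nu_{XX}$ or $\nu_{X'X'}$ in place of $|\nu|$. Both sides are invariant under the shifts, so it is enough to test them on $|\sum_xg(x)e^{ip\cdot x}|^2$ with $g$ finitely supported in the plane. The claim is then $[X_g,X_g]\leq\|X_g\|_2^2$ for $X_g=\sum g(x)\tau_xX$, and likewise for $X'$. This is the Schwarz inequality.

By Eq.~(\ref{spectral}), $\sigma_n=J(t^{n-L}e^{-ins}\nu\,ds/2\pi)$ for $n\geq L$. Hence, for $0<z<1$,
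\begin{equation}
\sum_nz^{|n|}\sigma_n=\sum_{|n|<L}z^{|n|}\sigma_n+2\,{\rm Re}\,J\Big(\frac{z^Le^{-iLs}}{1-zte^{-is}}\,\nu\,\frac{ds}{2\pi}\Big).
\end{equation}
The left side tends weakly to $\sigma$ as $z\uparrow1$. We have $|1-zte^{-is}|\geq|\sin s|=|\sin(\alpha\cdot p/2)|$. With $B=4L$, Eq.~(\ref{marginal}) therefore gives
\begin{equation}
|\sin(\alpha\cdot p/2)|\,\sigma\leq B\,E_\alpha\sigma.
\label{any}
\end{equation}
Moreover ${\rm Re}\,(1-zte^{-is})^{-1}\geq0$, and $|e^{-iLs}-1|\leq L|\sin s|$ because $L$ is even. So the real part of $e^{-iLs}/(1-zte^{-is})$ is at least $-L$. When $\nu$ is negative this yields
\begin{equation}
\sigma\leq B\,E_\alpha\sigma\qquad\text{if }\Theta O=-O.
\label{odd}
\end{equation}

{\it Step 3: five reflections.} Let $\alpha_1,\dots,\alpha_4$ be the orthogonal vectors $\ee_1\pm\ee_3$, $\ee_2\pm\ee_4$, and put $\omega_i=|\sin(\alpha_i\cdot p/2)|$. Multiplication by $\omega_i$ commutes with $E_{\alpha_j}$ for $j\neq i$. Four applications of Eq.~(\ref{any}) give
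\begin{equation}
\omega_1\omega_2\omega_3\omega_4\,\sigma\leq B^4E_{\alpha_1}E_{\alpha_2}E_{\alpha_3}E_{\alpha_4}\sigma=B^4G(0)\,dp.
\end{equation}
Thus $\sigma\leq(8B^2)^4G(0)\,dp$ outside the set $\mathcal N=\{\min_i\omega_i<1/(8B)\}$.

Now take $\alpha=\ee_1-\ee_2$. Since $\alpha\cdot\alpha_i=\pm1$ for every $i$, the set $\mathcal N$ occupies a fraction at most $4/(8B)$ of each circle $\{p+s\alpha\}$. Using Eq.~(\ref{odd}) on $\mathcal N$, we obtain
\begin{equation}
E_\alpha\sigma\leq(8B^2)^4G(0)\,dp+B\,E_\alpha\big(1_{\mathcal N}E_\alpha\sigma\big)\leq(8B^2)^4G(0)\,dp+\tfrac12E_\alpha\sigma.
\end{equation}
This bounds $E_\alpha\sigma$, and Eq.~(\ref{odd}) gives $\sigma\leq2B(8B^2)^4G(0)\,dp$. $\square$

\medskip The component $X_{\mu\nu}(0)$ of a covariant 2-form is odd under $x_\mu\leftrightarrow x_\nu$. If it depends only on links in $[-\ell,\ell]^4$, Lemma 3 applied to the six components gives
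\begin{equation}
\|X(f)\|_2\leq C\ell^{9/2}\,\|X_P\|_2\,\|f\|.
\label{twoform}
\end{equation}
A local 2-form that is rarely nonzero thus has a small structure factor at every momentum, however long the scalar correlation length is.

\section{The phase structure}

\subsection{The order parameter}

We first prove part (a) and the upper bound in part (b). Here $\kappa$ is arbitrary.

Let $|K|=n$. By Eq.~(\ref{fill}), the components of $w_KT_KM_K$ and their first derivatives in the plaquette angles are bounded by $Cn^2$. They vanish unless $|\theta_P|\geq\frac12$ throughout $K$, and they involve only plaquettes of $Q_K$. At most $C^n$ such sets have a given plaquette in $Q_K$. Lemma 1 therefore gives
\begin{equation}
\|Y^{(n)}_P\|_2\leq\big(Ce^{-0.03\beta}\big)^n.
\end{equation}
It also shows that the row and column sums of the matrix $\av{|\partial Y^{(n)}_P/\partial\theta_{P'}|}$ are at most $(Ce^{-0.06\beta})^n$. We apply Eq.~(\ref{twoform}) to the first bound and the Schur test to the second. For an absolute $\beta_0$ and all $\beta\geq\beta_0$, the result is
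\begin{equation}
\|Y^{(n)}(f)\|_2\leq\eps^n\|f\|,\qquad\big|\av{\partial_bY^{(n)}(f)}\big|\leq\eps^n\|f\|\,\|db\|,
\label{Ybounds}
\end{equation}
where $\partial_b$ now differentiates along the shift $A\to A+tb$. We take $\beta_0$ large enough that also $\eps\leq\frac16$, $|\av{h'(\theta_P)}-1|\leq\eps$ and $64\beta<e^{\beta/100}$. The series for $F$ then converges in $L^2$ and almost surely, and
\begin{equation}
\|F(f)-F^{(N)}(f)\|_2\leq2\eps^{N+1}\|f\|.
\label{tail}
\end{equation}
The same counting shows that $F_P=\theta_P$ except with probability $Ce^{-0.06\beta}$.

To prove $dF=0$, suppose that $w_K>0$. Then $|\theta_P|<1$ on $\partial K$. In a hypercube containing a plaquette of $K$, every cube without a face in $K$ has all its faces in $\partial K$, so $M_K=M$ on that hypercube. On all other hypercubes $M_K=0$. Thus $dM_K=0$, and Eq.~(\ref{fill}) gives
\begin{equation}
dF=M-\sum_Kw_KM_K.
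\end{equation}
Given $A$, mark each plaquette independently with probability $u(\theta_P)$. Then $w_K$ is the probability that $K$ is a connected component of the marked set. By Lemma 1 and the count of connected sets, all components are almost surely finite. A cube with $M\neq0$ has a face that is certainly marked, and all its marked faces lie in one component. The weights $w_K$ of the sets containing one of its faces therefore add up to one. This proves $dF=0$.

For the upper bound, replace $\theta_P$ by $\theta_P+tf_P$ in Eq.~(\ref{model}). The partition function has nonnegative Fourier coefficients in the variables $tf_P$, so it is largest at $t=0$. Its second derivative gives
\begin{equation}
\beta^2\av{(\sin\theta,f)^2}\leq\beta\sum_Pf_P^2\av{\cos\theta_P}\leq\beta\|f\|^2.
\end{equation}
Since $|h(t)-\sin t|\leq C|t|^3$, Lemma 1 and Eqs.~(\ref{twoform}) and (\ref{tail}) imply
\begin{equation}
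\|F(f)\|_2\leq\big(\beta^{-1/2}+C\beta^{-3/2}+2\eps\big)\|f\|\leq e_+\|f\|.
\end{equation}
So $F(f)$ extends continuously to all $f\in\ell^2$. The operator $\mathsf P=d\Delta^{-1}d^*$ projects on the closure of the exact test forms, and $1-\mathsf P$ on the closure of the coexact ones. As $dF=0$, we have $F(f)=F(\mathsf Pf)$. Finally $\|\mathsf Pf\|^2=(j,\Delta^{-1}j)$, which proves the upper bound in Eq.~(\ref{main}).

In particular $F(f)$ depends only on $j=d^*f$. It defines a real vector potential, smeared with conserved currents, by $\mathcal A(j)=F(f)$. Let $D_{\mu\nu}(p)$ be its transverse covariance, that is, the Landau gauge propagator. The trace of $D$ is the gauge invariant part of the order parameter $\av{A^\mu A_\mu}$ of \cite{Jora}. If $S_{\mu\nu}(p)$ is the structure factor of $F_{\mu\nu}$, then
\begin{equation}
|\hat p|^2\,{\rm tr}\,D(p)=\sum_{\mu<\nu}S_{\mu\nu}(p).
\end{equation}
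Write $S=S_{12}$, and let $S_N$ be the structure factor of $F^{(N)}_{12}$. The upper bound and Eq.~(\ref{tail}) say that, for almost every $p$,
\begin{equation}
S\leq e_+^2\gamma,\qquad\big|\sqrt S-\sqrt{S_N}\big|\leq2\eps^{N+1},\qquad\text{where}\quad\gamma(p)=\frac{|\hat p_1|^2+|\hat p_2|^2}{|\hat p|^2}.
\label{density}
\end{equation}

\subsection{Higgs and confinement phases}

Suppose that $\beta\geq\beta_0$ and that local gauge invariant observables have summable connected correlations, as they do in a massive phase. Then each $S_N$ is continuous. By Eq.~(\ref{density}), so is their uniform limit $S$. Since $\gamma$ vanishes at nonzero momenta with $p_1=p_2=0$, we get $S(0)=0$. Consequently
\begin{equation}
|\hat p|^2\,{\rm tr}\,D(p)\longrightarrow0\qquad(p\to0),
\label{massive}
\end{equation}
and the order parameter has no massless pole.

For $q=1$ and $\lambda=\infty$, exponential clustering is known when $\beta$ is small, and when $\kappa$ is sufficiently large depending on $\beta$ \cite{OS,Fradkin}. These are the confinement and Higgs regimes. Equation (\ref{massive}) applies to the second of them. Part (c) of the theorem shows that neither regime enters the region $\beta\geq\beta_0$, $\kappa<\kappa_c$.

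\subsection{The Coulomb phase}

From now on $\kappa<\kappa_c(\lambda)$.

\medskip\noindent{\it The lower bound in (b).} Integrating out the scalar in a finite box leaves the smooth periodic action $\Gamma(A)=-\beta\sum_P\cos\theta_P+W_\Lambda(qA)$. Lemma 2(i) gives, for every configuration,
\begin{equation}
\partial_b^2\Gamma\leq\beta\|db\|^2+q^2\Pi_\Lambda(b).
\end{equation}
We insert this in the classical Bogoliubov inequality \cite{Mermin}. A Hessian bound is used in a similar way for the sine-Gordon model in \cite{Bhattacharya}. For a smooth local $O$, integration by parts gives $\av{\partial_bO}_\Lambda=\av{O\,\partial_b\Gamma}_\Lambda$ and $\av{(\partial_b\Gamma)^2}_\Lambda=\av{\partial_b^2\Gamma}_\Lambda$. By the Schwarz inequality and Lemma 2(ii), in infinite volume
\begin{equation}
\av{\partial_bO}^2\leq(\beta+q^2\chi)\,\|db\|^2\,\av{O^2}.
\label{bog}
\end{equation}
Choose $O=F^{(N)}(db)$. By Eq.~(\ref{Ybounds}),
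\begin{equation}
\av{\partial_bO}\geq\Big(\av{h'(\theta_P)}-\sum_{n\geq1}\eps^n\Big)\|db\|^2\geq(1-3\eps)\|db\|^2.
\end{equation}
The monopole correction enters only through the factor $1-3\eps$ and is never compared with $\chi$. This is why $\beta_0$ is independent of $\kappa$, $\lambda$ and $q$.

Letting $N\to\infty$ in Eq.~(\ref{bog}) gives $\|F(db)\|_2\geq e_-\|db\|$. By continuity $\|F(f)\|_2=\|F(\mathsf Pf)\|_2\geq e_-\|\mathsf Pf\|$. This completes the proof of (b).

\medskip\noindent{\it Proof of (c).} Put $\eta=2\eps^{N+1}$. Our choices of $\beta_0$ and $N$ give
\begin{equation}
e_-^2\geq\frac1{4\beta(1+q^2\chi)}>16\exp[-(N+1)\beta/20]=4\eta^2.
\end{equation}
By (b) and Eq.~(\ref{density}), almost everywhere
\begin{equation}
\big(e_-\sqrt\gamma-\eta\big)_+^2\leq S_N\leq\big(e_+\sqrt\gamma+\eta\big)^2.
\label{cones}
\end{equation}
Let $G$ be the two point function of $F^{(N)}_{12}$ and let $\alpha=\ee_1-\ee_2$. In Eq.~(\ref{spectral}) the measure $\nu$ is negative and $e^{ik\cdot\alpha}=1$. For large $m$ it follows that
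\begin{equation}
|G(y)|\leq-G(m\alpha)\qquad\text{whenever }|\alpha\cdot y|\geq2m.
\label{dominate}
\end{equation}
Suppose that $m^4G(m\alpha)\to0$ along a sequence. Along a subsequence the bounded functions $S_N(p/m)$ converge weak-$*$ to some $S_*\in L^\infty(\mathbb R^4)$. The limit obeys Eq.~(\ref{cones}) with $\gamma$ replaced by $\gamma_*=(p_1^2+p_2^2)/|p|^2$.

Let $g(y)=\int\tilde g(p)e^{-ip\cdot y}d^4p$ be smooth with compact support in $|\alpha\cdot y|>2$. By Eq.~(\ref{dominate}),
\begin{equation}
\int S_N(p/m)\,\tilde g(p)\,d^4p=\sum_yG(y)\,g(y/m)=O\big(m^4|G(m\alpha)|\big)\longrightarrow0.
\end{equation}
So the Fourier transform of $S_*$ is supported in $|\alpha\cdot y|\leq2$. If $\zeta$ is a Schwartz function whose Fourier transform equals one on $[-3,3]$, then $S_*(p)=\int\zeta(s)S_*(p+s\alpha)\,ds$. Therefore
\begin{equation}
\|S_*(\cdot+s\alpha)-S_*\|_\infty\leq|s|\,\|\zeta'\|_1\|S_*\|_\infty .
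\end{equation}
On the other hand, fix $s>0$. There are open sets of momenta with $|p|/s$ and $\gamma_*(p)$ arbitrarily small, and on them $\gamma_*(p+s\alpha)$ is arbitrarily close to one. By Eq.~(\ref{cones}) the left side is then at least $(e_--\eta)^2-\eta^2=e_-(e_--2\eta)>0$, for every $s>0$. This is a contradiction for small $s$, and the theorem is proved. $\square$

\medskip\noindent{\it The propagator and the potential.} Equation (\ref{main}) states that the three transverse eigenvalues of $|\hat p|^2D(p)$ lie in $[e_-^2,e_+^2]$ almost everywhere. In contrast with Eq.~(\ref{massive}),
\begin{equation}
\frac{3e_-^2}{|\hat p|^2}\leq{\rm tr}\,D(p)\leq\frac{3e_+^2}{|\hat p|^2}.
\end{equation}
As in \cite{Jora}, a static potential can be read from the propagator. Let $\varrho$ be a neutral, finitely supported charge distribution on $\mathbb Z^3$. Let $j_T$ be the current of these charges at rest for a time $T$, closed by fixed spatial currents at both ends. To second order in the charges their energy is $\av{\mathcal A(j_T)^2}/2T$. The two ends contribute $O(1)$ to $(j_T,\Delta^{-1}j_T)$, and summing the four dimensional Green function over time gives the three dimensional one. Every limit point $\mathcal E$ of the energy as $T\to\infty$ thus satisfies
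\begin{equation}
\frac{e_-^2}2\sum_{\mathbf x,\mathbf y}\varrho_{\mathbf x}V(\mathbf x-\mathbf y)\varrho_{\mathbf y}\ \leq\ \mathcal E\ \leq\ \frac{e_+^2}2\sum_{\mathbf x,\mathbf y}\varrho_{\mathbf x}V(\mathbf x-\mathbf y)\varrho_{\mathbf y},
\label{coulomb}
\end{equation}
where $V(\mathbf r)\sim1/(4\pi|\mathbf r|)$ is the lattice Coulomb potential.

\section{Conclusions}

The compact abelian Higgs model is in a Coulomb phase on the whole region $\beta\geq\beta_0$, $0\leq\kappa<\kappa_c(\lambda)$, for every charge and every quartic coupling. The propagator and the static energy are bounded on both sides by their Coulomb forms. For fixed $\kappa$, $\lambda$ and $q$, both constants equal $e^2(1+O(e^2))$, so the result of \cite{Jora} for a decoupled scalar is the leading term at weak coupling. The same order parameter has no pole in any massive phase with $\beta\geq\beta_0$.

The Coulomb--Higgs line is expected to end at $\kappa_c(\lambda)$ as $\beta\to\infty$ \cite{Fradkin}. If so, the range of $\kappa$ cannot be enlarged to any fixed value above $\kappa_c$. We have not proved this converse, and we have not computed $\beta_0$. Equation (\ref{coulomb}) concerns the energy at second order in the test charges; we make no claim about the full Wilson loop potential.

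\end{document}
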